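# Rational curves and Picard groups of Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite groups of Lie type whose Deligne–Lusztig varieties are all unirational. In types $A$, ${}^2A_{2n-1}$, $B$, $C$, $D$, ${}^2D$, $E_6$ and $E_7$, every irreducible Deligne–Lusztig variety has a purely inseparable rational parametrization. In types ${}^2A_{2n}$, ${}^3D_4$, ${}^2E_6$, $E_8$, $F_4$ and $G_2$, the Coxeter variety contains no rational curve and, with two exceptions over $\mathbb F_2$, is algebraically hyperbolic. Outside type ${}^2A_{2n}$ and the Suzuki and Ree groups, we also show that the standard compactifications are simply connected with torsion-free Picard group. As a consequence, the torsion in the Picard group of a non-Coxeter variety $X(w)$ is, away from explicit primes, the character group of the finite torus $T^{wF}$.

## 1 Introduction

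The varieties of Deligne and Lusztig [DL] were introduced for the sake of their $\ell$-adic cohomology, and much less is known about their geometry. Their canonical classes have been studied by Hansen [Ha1], Rodier [Rod] and Görtz–Schröer [GS], and their coherent cohomology by Wang [Wan]. Hansen [Ha2] and Barinaga [Bar] studied their Picard and Chow groups. The basic example is Drinfeld's half space, an open subset of affine space with a rational compactification. We ask how much of this picture survives in general: are Deligne–Lusztig varieties unirational, are their compactifications simply connected, and what is the torsion in their Picard groups?

Let $G$ be a simple, simply connected group over $k=\overline{\mathbb F}_p$, and let $F$ be the Frobenius of an $\mathbb F_q$-structure. A word $w$ of length $r$ in the simple reflections defines an $r$-dimensional variety $X(w)$ with a smooth compactification $\overline X(w)$. Reduced words give the classical Deligne–Lusztig varieties. We say that $w$ has *full $F$-support* if every $F$-orbit of simple reflections occurs in it, and that $w$ is *$F$-Coxeter* if every orbit occurs exactly once. Our main result holds for every $q$.

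**Theorem A.** *Let $w$ be a word of length $r$ and full $F$-support, and let $c$ be an $F$-Coxeter word.*

1. *If $G^F$ is of type $A_n$, ${}^2A_{2n-1}$, $B_n$, $C_n$, $D_n$, ${}^2D_n$, $E_6$ or $E_7$, there is a dominant, purely inseparable rational map $\mathbb P^r\dashrightarrow X(w)$.*
2. *If $G^F$ is of type ${}^2A_{2n}$, ${}^3D_4$, ${}^2E_6$, $E_8$, $F_4$ or $G_2$, no rational curve on $\overline X(c)$ meets $X(c)$. Suppose moreover that $q>2$ in types ${}^2A_2$ and $G_2$, and let $H$ be ample on $\overline X(c)$. Then there is $\varepsilon>0$ such that every integral curve $C\subset\overline X(c)$ of geometric genus $g$ meeting $X(c)$ satisfies*
$$2g-2\ \ge\ \varepsilon\,(H\cdot C).$$

Thus all Deligne–Lusztig varieties of $G^F$ are unirational if and only if $F$ fixes a simple root that has coefficient $1$ in the highest root.

Inseparability cannot be avoided in item 1. In type ${}^2A_3$ one meets the Fermat surface of degree $q+1$, which is of general type for $q\geq4$ and was shown to be unirational by Shioda [Shi]. Our proof fibres $X(w)$ in forms of the additive group. For Coxeter varieties of type ${}^2D$, the corresponding curves are known as twistor lines on Ogus's period spaces [BL].

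The same example shows that positivity of the canonical class cannot prove item 2. We instead bound the degrees of line bundles inside the tangent bundle, using flags that exist only over the perfect closure of the function field of the curve. Excluding rational curves by means of differentials is an idea of Bogomolov, which Church [Chu] adapted to product-quotient surfaces in characteristic $p$. The margin here is narrow. With $[n]=1+q+\dots+q^{n-1}$, type $E_8$ comes down to the inequality $[n-1]/[n]>1/[2]+1/[3]$ for $n=5$. The inequality fails for $n=4$, which corresponds to $E_7$.

In type ${}^2A_{2n}$ it was already known that $\overline X(c)$ is not unirational, since its Albanese variety is nonzero ([Lus], [Che]). In the other five types of item 2 there is no such obstruction.

**Theorem B.** *Suppose $G^F$ is not of type ${}^2A_{2n}$, and let $w$ have full $F$-support. Then $\overline X(w)$ is simply connected and $\operatorname{Pic}\overline X(w)$ is free of finite rank.*

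Barinaga computed $\operatorname{Pic}X(w)$ integrally for the longest element and for some further elements in type $A$ [Bar, Section 3]. Theorem B leads to a uniform explanation of the groups found there, valid for all non-Coxeter words. Put
$$\widehat T_w=X^*(T)/(F^*w^{-1}-1)X^*(T),$$
the character group of the finite torus $T^{wF}$, and define $m$ as follows.

| Type of $G^F$ | $A,\ D,\ E$ | $B,\ C,\ F_4$ | $G_2$ | ${}^2A_{2n-1},\ {}^2D,\ {}^2E_6$ | ${}^3D_4$ |
|---|---|---|---|---|---|
| $m$ | $1$ | $2$ | $3$ | $q+1$ | $q^2+q+1$ |

**Theorem C.** *Suppose $G^F$ is not of type ${}^2A_{2n}$, and let $w$ have full $F$-support and not be $F$-Coxeter. Pulling back line bundles from $G/B$ gives an injection*
$$\widehat T_w\hookrightarrow \operatorname{Pic}(X(w))_{\rm tors}$$
*whose cokernel is killed by $m$ times a power of $p$. It is an isomorphism if every $F$-orbit occurs at least twice in $w$.*

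In untwisted type $A$, Theorem C and the recursion of [Bar, Section 4.6] together determine $\operatorname{Pic}X(w)$ up to $p$-torsion. We do not determine the cokernel in Theorem C, which can be nonzero. Nor do we decide the unirationality of individual non-Coxeter varieties in the types of Theorem A(2). The Suzuki and Ree groups are left aside throughout; their Coxeter varieties dominate curves of positive genus [Lus], so they are not unirational.

Section 2 collects charts and line bundles. Theorem A is proved in Section 3, and Theorems B and C in Section 4. The Appendix contains examples.

### 1.1 Notation and conventions

- We fix an $F$-stable maximal torus and Borel subgroup $T\subset B$. The set of nodes of the Dynkin diagram is $S$, numbered as in Bourbaki.
- For $i\in S$ we have the simple root $\alpha_i$, the reflection $s_i$, the fundamental weight $\omega_i$ and the maximal parabolic $P_i$. For $i\ne j$ put $a_{ij}=-\langle\alpha_i,\alpha_j^\vee\rangle$.
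- The line bundles $\mathcal L(\lambda)$ on $G/B$ are normalized so that dominant weights give globally generated bundles. Picard groups are written additively.
- Points of $G/B$ are *chambers*, and points of $G/P_i$ are *vertices of type $i$*. Vertices are *incident* if they belong to a common chamber. The *rational chambers* $(G/B)^F$ are the chambers of the building of $G^F$.
- We put $[n]_Q=1+Q+\dots+Q^{n-1}$ and $[n]=[n]_q$.

## 2 Deligne–Lusztig varieties

### 2.1 Compactifications and charts

For a word $w=s_{i_1}\cdots s_{i_r}$, let $\overline X(w)$ be the variety of sequences of chambers $(\mathbf b_0,\dots,\mathbf b_r)$ such that $\mathbf b_r=F\mathbf b_0$ and each pair $(\mathbf b_{j-1},\mathbf b_j)$ is in relative position $1$ or $s_{i_j}$. Let $D_j$ be the locus $\mathbf b_{j-1}=\mathbf b_j$. The *boundary* is $\bigcup_j D_j$, and $X(w)$ is its complement.

**Proposition 2.1** ([DL, 9.11], [DMR, Section 2.3], [BR]). *The variety $\overline X(w)$ is smooth and projective of pure dimension $r$. The $D_j$ are smooth divisors with normal crossings, and their intersections are the varieties $\overline X(v)$ for the subwords $v$ of $w$.*

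*Let $J\subset S$ be the union of the $F$-orbits occurring in $w$. The group $G^F$ permutes the components of $\overline X(w)$ transitively. Each is isomorphic to the variety attached to $w$ in the Levi subgroup $L_J$, and its rational chambers form a residue of type $J$. In particular, $\overline X(w)$ is irreducible if $J=S$.*

Let $V$ be the unipotent radical of the Borel subgroup opposite to $B$, and let $y_i\colon\mathbb G_a\to V$ parametrize the root subgroup of $-\alpha_i$. Let $A(w)\subset\overline X(w)$ be the open subset where all $\mathbf b_j$ lie in the big cell $VB/B$. Its complement is the support of an ample divisor. Writing $\mathbf b_j=v\,y_{i_1}(t_1)\cdots y_{i_j}(t_j)B$, we find
$$A(w)=\{(v,t)\in V\times\mathbb A^r:\ v^{-1}F(v)=y_{i_1}(t_1)\cdots y_{i_r}(t_r)\}.\tag{2.1}$$
By Lang's theorem, $A(w)\to\mathbb A^r$ is an étale $V^F$-torsor. For Coxeter elements this chart is due to Lusztig [Lus, Section 2].

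### 2.2 Line bundles

Let $\mathcal L_j(\lambda)$ be the pullback of $\mathcal L(\lambda)$ along $\mathbf b_j$. By construction,
$$\mathcal L_{j-1}(\omega_i)=\mathcal L_j(\omega_i)\quad(i\ne i_j),\qquad \mathcal L_r(\lambda)=\mathcal L_0(F^*\lambda).\tag{2.2}$$
Let $i=i_j$. Forgetting the vertex of type $i$ makes $G/B$ the projectivization of a rank two bundle, with tautological subbundle $\mathcal L(-\omega_i)$ and quotient $\mathcal L(-s_i\omega_i)$. The divisor $D_j$ is the zero scheme of the resulting map $\mathcal L_{j-1}(-\omega_i)\to\mathcal L_j(-s_i\omega_i)$. Hence, as in [DL, Section 9],
$$D_j=\mathcal L_{j-1}(\omega_i)-\mathcal L_j(s_i\omega_i)=\mathcal L_{j-1}(\omega_i)+\mathcal L_j(\omega_i)-\sum_{l\ne i}a_{il}\,\mathcal L_j(\omega_l).\tag{2.3}$$

Let $\Pi$ be the abstract abelian group generated by symbols $\mathcal L_j(\lambda)$, additive in $\lambda$, subject to (2.2). It maps to $\operatorname{Pic}\overline X(w)$, and (2.3) defines elements $D_j\in\Pi$.

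**Lemma 2.2.** *Let $w$ have full $F$-support. Then $\Pi$ is generated by the $r$ elements $H_j=\mathcal L_{j-1}(\omega_{i_j})$, and $\mathcal L_0$ induces an isomorphism $\widehat T_w\cong\Pi/\langle D_1,\dots,D_r\rangle$. Some integral linear combination of the $D_j$ is ample.*

*Proof.* Given $\mathcal L_j(\omega_i)$, use (2.2) to increase $j$ until the next letter is $s_i$. On reaching $j=r$, continue with $q\,\mathcal L_0(\omega_{F^{-1}(i)})$. This process stops because the orbit of $i$ occurs in $w$, which proves the first claim.

Modulo the $D_j$, the relations become $\mathcal L_{j-1}(\lambda)=\mathcal L_j(s_{i_j}\lambda)$ and $\mathcal L_r(\lambda)=\mathcal L_0(F^*\lambda)$ for all $\lambda$. This proves the second claim.

The group $\widehat T_w$ is finite, as the eigenvalues of $F^*w^{-1}$ have absolute value $q$. So a multiple of the ample class $\sum_{i,j}\mathcal L_j(\omega_i)$ is a combination of the $D_j$. ∎

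**Lemma 2.3.** *Suppose $G^F$ is not of type ${}^2A_{2n}$, and let $w$ be a word of length $r\ge1$ whose letters lie in one $F$-orbit $O$. Then each component of $\overline X(w)$ is isomorphic to $(\mathbb P^1)^r$, with $H_1,\dots,H_r$ the standard basis of its Picard group.*

*Proof.* The nodes of $O$ are pairwise non-adjacent, so the flag variety of $L_O$ is $(\mathbb P^1)^{O}$. As in the previous proof, the defining equations say exactly that each coordinate of each chamber is the image, under a prescribed power of $F$, of one of $r$ free coordinates. The $j$-th free coordinate is the vertex of type $i_j$ of $\mathbf b_{j-1}$. ∎

## 3 Rational curves

### 3.1 The unirational types

For $J\subset S$, let $\Phi_J$ be the root system of $L_J$. We call an $F$-stable subset $J$ *admissible* if it is empty, or if it has an admissible subset $J'\subsetneq J$ such that no two roots in $\Phi_J^+\setminus\Phi_{J'}$ add up to a root. The condition on roots holds if $J\setminus J'$ contains at most one node of each connected component of $J$, and that node has coefficient $1$ in the highest root of its component.

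In the types of Theorem A(1), the set $S$ is admissible:

- In types $A_n$ and $B_n$, remove the nodes $1,2,\dots,n$ in turn.
- In type $C_n$, first remove the node $n$.
- In types $D_n$ and ${}^2D_n$, remove $1,\dots,n-2$ in turn, and then $\{n-1,n\}$.
- In type ${}^2A_{2n-1}$, remove the middle node, and then the other orbits one by one.
- In types $E_6$ and $E_7$, use $E_7\supset E_6\supset D_5$.

In types ${}^3D_4$, ${}^2E_6$, $E_8$, $F_4$ and $G_2$, every *proper* $F$-stable subset is admissible. Indeed, it is a disjoint union of diagrams from the list above and of copies of a type $A$ diagram that are permuted freely by the diagram automorphism.

**Proposition 3.1.** *Let $w$ be a word of length $r$ such that the union $J$ of the $F$-orbits occurring in $w$ is admissible. For each component $Y$ of $\overline X(w)$, the fields $k(Y)$ and $k(\mathbb P^r)$ have $k$-isomorphic perfect closures.*

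*Proof.* We work in $L_J$, so that $Y$ contains the irreducible chart $A(w)$, and argue by induction on $J$. The case $J=\varnothing$ is trivial. Choose $J'$ as in the definition. Then $V=N\rtimes V'$, where $V'=V\cap L_{J'}$ and $N$ is commutative, and both factors are $F$-stable.

Let $M\neq\varnothing$ be the set of positions $j$ with $i_j\notin J'$, and let $w'$ be the word obtained by deleting them. Write $v=nv'$ in (2.1). The projection of the equation to $V'$ says that $(v',(t_j)_{j\notin M})$ lies in the chart $A'$ of $w'$ for $L_{J'}$. The remaining condition is
$$n^{-1}F(n)=\prod_{j\in M}g_j\,y_{i_j}(t_j)\,g_j^{-1},\qquad\text{where } g_j=v'\prod_{l<j,\ l\notin M}y_{i_l}(t_l).$$
Here each $g_j$ depends only on the point of $A'$.

Fix $j_0\in M$, put $t=t_{j_0}$, and write $t_j=tz_j$ for $j\in M$. Let $E$ be the field obtained from $k(A')$ by adjoining the $|M|-1$ variables $z_j$ with $j\ne j_0$. Since $N$ is commutative, the left side of the equation is a homomorphism in $n$, and the right side is a homomorphism in $t$ defined over $E$. The equation therefore defines a closed subgroup $\mathcal H\subset(\mathbb G_a\times N)_E$, finite and étale over $\mathbb G_{a,E}$.

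The dense open subset $t\ne0$ of $\mathcal H$ is the generic fibre of $A(w)\cap\{t\neq0\}\to A'\times\mathbb A^{|M|-1}$. Hence $\mathcal H$ is irreducible, with function field $k(Y)$. A smooth connected unipotent group of dimension one over a perfect field is isomorphic to $\mathbb G_a$. So $k(Y)$ and $E(x)$, with $x$ a variable, have isomorphic perfect closures. The induction hypothesis for $w'$ finishes the proof. ∎

*Proof of Theorem A(1).* By Proposition 3.1 and finite generation, $k(X(w))$ embeds in $k(x_1^{1/p^a},\dots,x_r^{1/p^a})$ for some $a$, and this extension is purely inseparable. ∎

### 3.2 Heights of flags

Let $C$ be a smooth projective curve of genus $g$, and let $K$ be the perfect closure of $k(C)$. In the rest of this section, chambers and vertices are $K$-points. The Frobenius acts bijectively on them, and both $F$ and $F^{-1}$ preserve incidence.

A chamber $\mathbf b$ is a morphism $C'\to G/B$ from a finite purely inseparable cover of $C$. Put
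$$h_{\mathbf b}(\lambda)=\deg\mathbf b^*\mathcal L(\lambda)\,/\deg(C'/C).$$
The number $h_{\mathbf b}(\omega_i)\geq 0$ depends only on the vertex $x$ of type $i$ of $\mathbf b$. We call it the *height* $h(x)$. It satisfies $h(Fx)=q\,h(x)$.

A vertex defined over $k(C)$ is *stationary* if the morphism $C\to G/P_i$ has zero differential. If $x$ is defined over $k(C)$, then $Fx$ is stationary.

**Lemma 3.2.**

1. *A family of vertices, one of each type, is a chamber as soon as any two of adjacent types are incident.*
2. *Let $\mathbf b,\mathbf b'$ be chambers over $k(C)$ in relative position $s_i$. If both of their vertices of type $i$ are stationary, then so are their vertices of types adjacent to $i$.*
3. *Let $J\subset S$ and $i\notin J$. Let $\mathbf b$ be a chamber whose vertices of types in $J\cup\{i\}$ are defined over $k(C)$. Suppose that those of types in $J$ are stationary and that the one of type $i$ is not. Then $2-2g\le h_{\mathbf b}(\gamma)$ for some positive root $\gamma$ that involves $\alpha_i$ and no $\alpha_j$ with $j\in J$.*

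*Proof.* (1) We may work over an algebraic closure of $K$ and add one node at a time. Suppose the vertices with types in a connected set $J$ form a partial flag, and let $j\notin J$ be adjacent to $i\in J$. Since the diagram is a tree, the component of $S\setminus\{i\}$ containing $j$ is disjoint from $J$. The stabilizer of the partial flag therefore acts transitively on the vertices of type $j$ incident to its vertex of type $i$. So each of these extends the flag.

(2) The scheme-theoretic intersection $P_i\cap{}^{s_i}P_i$ is smooth, and is generated by $T$ and root subgroups. Its roots $\gamma$ satisfy $\langle\omega_i+s_i\omega_i,\gamma^\vee\rangle\ge0$. As $\omega_i+s_i\omega_i=\sum_{j\ne i} a_{ij}\omega_j$, this group lies in $P_j$ for every $j$ adjacent to $i$. Thus the vertex of type $j$ is the image of the pair of vertices of type $i$ under the morphism $G/(P_i\cap{}^{s_i}P_i)\to G/P_j$. Now apply the chain rule.

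(3) Consider the projection from flags of type $J\cup\{i\}$ to flags of type $J$. By hypothesis, the differential gives a nonzero map from $T_C$ to the pullback of its relative tangent bundle. On a cover $C'$ over which $\mathbf b$ is defined, this bundle has a filtration with quotients $\mathbf b^*\mathcal L(\gamma)$, for $\gamma$ as in the statement. The pullback of $T_C$ to $C'$ maps nontrivially to one of these quotients. ∎

In item 3 we are free to choose the remaining vertices of $\mathbf b$ over $K$. This freedom is the key to the next subsection.

### 3.3 The hyperbolic types

Let $G^F$ be as in Theorem A(2). The cyclic shift $(\mathbf b_0,\dots,\mathbf b_r)\mapsto(\mathbf b_1,\dots,\mathbf b_r,F\mathbf b_1)$ is a finite universal homeomorphism respecting boundaries. It preserves the geometric genus of curves and changes their degrees by a bounded factor. Any two $F$-Coxeter elements are related by cyclic shifts [Lus, Lemma 1.8], so it suffices to treat one of them.

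We choose a *centre* $b\in S$ and *arms* as in Table 1. Let $c$ be $s_b$ followed by the reflections of the arms, each arm read from the centre outwards. The last two columns of the table are explained below.

| Type | $b$ | Arms | $(n,Q,\eta)$ | Inequality at $b$ |
|---|---|---|---|---|
| $G_2$ | 2 | (1) | $(2,q,1)$ | $3u\le q+1$ |
| ${}^2A_{2l}$ | $l$ | $(l-1,\dots,1)$ if $l\geq 2$ | $(l,q^2,1)$ | $u+q\le q^2+1$ |
| ${}^3D_4$ | 1 | (2) | $(2,q,[3])$ | $u\le q^3+1$ |
| $F_4$ | 2 | (1), (3,4) | $(2,q,1)$, $(3,q,1)$ | $u_2+2u_3\le q+1$ |
| ${}^2E_6$ | 3 | (1), (4,2) | $(2,q^2,1)$, $(3,q,q+1)$ | $u_2+u_3\le q^2+1$ |
| $E_8$ | 4 | (2), (3,1), (5,6,7,8) | $(2,q,1)$, $(3,q,1)$, $(5,q,1)$ | $u_2+u_3+u_5\le q+1$ |

*Table 1. Centres and arms.*

Let $C$ be the normalization of an integral curve meeting $X(c)$. We obtain chambers $\mathbf b_0,\dots,\mathbf b_r=F\mathbf b_0$ over $k(C)$. Let $x_i$ be the vertex of type $i$ of $\mathbf b_0$.

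Suppose $s_i$ occurs in $c$ and the orbit of $i$ has $e$ elements. The other vertices with types in this orbit do not change between $\mathbf b_0$ and $F\mathbf b_0$. They are therefore $Fx_i,\dots,F^{e-1}x_i$, and the step $s_i$ replaces $x_i$ by the stationary vertex $x_i'=F^ex_i$.

We say that an arm *moves* if the vertex of $\mathbf b_0$ at its first node is not stationary. If an arm does not move, then all its vertices are stationary, by Lemma 3.2(2) applied to its steps in turn. If $x_b$ were stationary, the same lemma would show that no arm moves, so that $C\to\overline X(c)$ would have zero differential. This is impossible for a map that is birational onto its image. Hence $x_b$ is not stationary, and $h(x_b)>0$.

Put $\chi=(2-2g)/h(x_b)$, and from now on divide all heights by $h(x_b)$. As the curve is not contained in the boundary, we have $D_j\cdot C\ge0$ for all $j$. By (2.3), these are linear inequalities on the heights. The first of them is
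$$1+h(x_b')\ \ge\ \sum_{i\ne b}a_{bi}\,h(x_i).\tag{3.1}$$

Now fix an arm, and temporarily label its nodes $1,\dots,n-1$ from the centre outwards. Let $e$ be the common size of their $F$-orbits, and put $Q=q^e$. Let $x_0$ be the set of vertices of $\mathbf b_0$ whose types are adjacent to the node $1$ and lie outside the arm. This set is $\{x_b\}$, with two exceptions. It is $\{x_b,Fx_b,F^2x_b\}$ in type ${}^3D_4$, and $\{x_b,Fx_b\}$ for the arm $(4,2)$ of ${}^2E_6$. In every case, the step $s_b$ replaces $x_0$ by $F^ex_0$.

Let $h(x_0)$ be the sum of the heights of the members of $x_0$, and set $h(x_n)=0$. The inequalities along the arm are
$$(1+Q)\,h(x_j)\ \ge\ Q\,h(x_{j-1})+h(x_{j+1})\qquad(1\le j<n).\tag{3.2}$$
We introduce the quantities
$$\eta=h(x_0),\qquad u=h(x_1),\qquad \delta_j=Q^{-j}h(x_j)-Q^{-j-1}h(x_{j+1})\quad(0\le j<n),$$
$$\tau=\eta-2+\sum_{i}a_{bi}\,h(x_i),$$
where the last sum runs over the nodes $i\neq b$ outside the arm. When there are several arms, we distinguish them by the value of $n$ and write $u_n$ for $u$. The last column of Table 1 is then (3.1).

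By definition and by (3.2),
$$\sum_j\delta_j=\eta,\qquad u=Q(\eta-\delta_0),\qquad Q\delta_j\ge\delta_{j-1}\quad(1\le j<n).\tag{3.3}$$
Call the arm *simple* if it is joined to $b$ by a single bond. Since $Q\eta=\eta+h(x_b')-1$, inequality (3.1) says for a simple arm that
$$Q\delta_0\ge\tau.\tag{3.4}$$

**Proposition 3.3.**

1. *If the arm moves, then $\chi\le\varphi:=Q\max_{1\le j<n}(\delta_j-\delta_0)$.*
2. *If the arm is simple and no other arm moves, then $\chi\le\psi:=\max_{0\le j<n}(\delta_j-\tau)$.*

*Proof.* In $\mathbf b_0$, replace each vertex $x_j$ of the arm by $F^{-ej}x_j$, and keep the other vertices. The vertex $x_{j+1}$ is incident to $F^ex_j$ for $0\le j<n-1$, because they occur in a common chamber of the sequence. So $F^{-e(j+1)}x_{j+1}$ is incident to $F^{-ej}x_j$. By Lemma 3.2(1) we obtain a chamber $\mathbf b^-$ over $K$.

Its vertices along the arm have heights $Q^{-j}h(x_j)$. Expanding simple roots in fundamental weights gives
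$$h_{\mathbf b^-}(\alpha_j)=\delta_j-\delta_{j-1}\quad(1\le j<n),$$
and also $h_{\mathbf b^-}(\alpha_b)=\delta_0-\tau$ if the arm is simple.

For (1), the chamber $F^e\mathbf b^-$ contains the stationary vertices $F^ex_0$ and the non-stationary vertex $x_1$. Apply Lemma 3.2(3) to it, with $J$ the set of types of $x_0$. The roots that occur are $\alpha_1+\dots+\alpha_j$, and they have degree $Q(\delta_j-\delta_0)$.

For (2), apply Lemma 3.2(3) to $\mathbf b^-$, with $i=b$ and $J$ the set of nodes other than $b$ outside the arm. The vertices of these types are stationary. The roots that occur are $\alpha_b+\alpha_1+\dots+\alpha_j$ for $0\le j<n$, and they have degree $\delta_j-\tau$. ∎

Let $\mathcal K$ be the set of nonnegative real vectors $(h(x_i))$, indexed by the nodes of the arms, that satisfy (3.1) and all the inequalities (3.2). It is a compact polytope, because these inequalities bound the coordinates successively from the centre outwards. For each arm, $\varphi$ and $\psi$ are continuous functions on $\mathcal K$.

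**Lemma 3.4.** *The following hold at every point of $\mathcal K$, for every arm.*

1. *We have $u\ge\eta\,(1-1/[n]_Q)$.*
2. *If $\varphi\ge0$, then $u\ge\eta Q/2$. If moreover $n\ge3$, then $u\ge\eta\,\big(Q/2+Q/(4Q+2)\big)$.*
3. *If the arm is simple and $\psi\ge0$, then $\tau\le\eta\,Q^{n-1}/[n]_Q$.*

*Proof.* Put $\sigma_l=1+Q^{-1}+\dots+Q^{1-l}=[l]_Q/Q^{l-1}$. By (3.3) we have $\eta\ge\sigma_n\delta_0$, which is (1).

For the rest we use the following observation. Let $d_0\ge0$ and $Qd_i\ge d_{i-1}$ for $1\le i\le l$, and suppose that $d_j\ge d_0$ for some $j\ge1$. Then $d_i\ge Q^{-i}d_0$ for $i<j$, and $d_i\ge Q^{j-i}d_0$ for $i\ge j$. Hence $d_1+\dots+d_l\ge\sigma_ld_0$.

For (2), apply this to $\delta_0,\dots,\delta_{n-1}$. We get $u/Q\ge\sigma_{n-1}\delta_0$, which also holds trivially if $\delta_0<0$. As $\delta_0=\eta-u/Q$, this reads $u\ge\eta Q\sigma_{n-1}/(1+\sigma_{n-1})$. Now use $\sigma_{n-1}\ge1$, and $\sigma_{n-1}\ge1+1/Q$ for $n\ge3$.

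For (3) we may assume $\tau\ge0$. By (3.4), the observation applies to $\tau,\delta_0,\dots,\delta_{n-1}$, and it gives $\eta\ge\sigma_n\tau$. ∎

*Proof of Theorem A(2).* We first treat the two cases in which $q=2$ is exceptional.

*Type ${}^2A_2$.* Lemma 3.2(3) gives $\chi\le h_{\mathbf b_0}(\alpha_b)=2-q$.

*Type $G_2$.* We have $q/(q+1)\le u\le(q+1)/3$. If the arm moves, then $\chi\le\varphi=2u-q\le(2-q)/3$. If it does not, Lemma 3.2(3) gives $\chi\le2-3u\le(2-q)/(q+1)$.

In both types we conclude that $g\geq1$ for all $q$, and that $\chi$ is bounded above by a negative constant for $q>2$.

In the other types we claim that, for each possible set of moving arms, the minimum of the bounds supplied by Proposition 3.3 is negative on all of $\mathcal K$. Suppose instead that all these bounds are nonnegative at some point, so that Lemma 3.4 applies. Put $\theta=q/(4q+2)$. The inequality $q^2>q+1$ gives
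$$2\theta>\frac1{[2]}>\frac2{[3]}.\tag{3.5}$$

*Type ${}^2A_{2l}$ with $l\ge2$.* Here $\tau=q-1\ge1>Q^{l-1}/[l]_Q$, contrary to Lemma 3.4(3).

*Type ${}^3D_4$.* Here $\tau=q^2+q-1$, so $[2]\tau-q[3]=q^2-q-1>0$, contrary to Lemma 3.4(3).

*Type $F_4$.* If the arm with $n=3$ moves, then $u_2+2u_3\ge1-1/[2]+q+2\theta>q+1$, contrary to (3.1). Otherwise we use the simple arm with $n=2$. For it, $\tau=2u_3-1\ge1-2/[3]>q/[2]$, contrary to Lemma 3.4(3).

*Type ${}^2E_6$.* If both arms move, then $u_2+u_3\ge q^2/2+(q+1)(q/2+\theta)>q^2+1$, contrary to (3.1). If the arm with $n=2$ does not move, then for the other arm
$$\tau=q-1+u_2\ \ge\ q-\frac1{q^2+1}\ >\ q-\frac q{[3]}=\frac{(q+1)q^2}{[3]}.$$
If the arm with $n=3$ does not move, then for the other arm $\tau=u_3-1\ge3\cdot\frac67-1>1$. Both conclusions contradict Lemma 3.4(3).

*Type $E_8$.* If the arms with $n=3$ and $n=5$ both move, then $u_2+u_3+u_5\ge q+2\theta+1-1/[2]$. If the arm with $n=2$ and another arm move, this sum is at least $q+\theta+1-1/[3]$. By (3.5) both bounds exceed $q+1$, contrary to (3.1).

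So there is an arm, with parameter $n\in\{2,3,5\}$, such that no other arm moves. If $n',n''$ are the other two parameters, then $\tau\ge1-1/[n']-1/[n'']$. Lemma 3.4(3) now gives
$$\frac{[n-1]}{[n]}-\frac1{[n']}-\frac1{[n'']}\le0.$$
For $n=2$ this contradicts (3.5). For $n=3$ and $n=5$, the left side equals
$$\frac{q^5+q^4-q^2-q-1}{[2][3][5]}\qquad\text{and}\qquad\frac{q^3-q-1}{[2][3][5]}$$
respectively, and both are positive. This proves the claim.

By compactness of $\mathcal K$, the number $\chi$ is bounded above by a negative constant independent of $C$. Finally, the degree on $C$ of the ample class $\sum_{i,j}\mathcal L_j(\omega_i)$ is at most a constant times the unnormalized height of $x_b$, because $\mathcal K$ is bounded. This gives the required $\varepsilon$ for this class, and hence for any ample class. ∎

**Corollary 3.5.** *In types ${}^3D_4$, ${}^2E_6$, $E_8$, $F_4$ and $G_2$, the Coxeter variety $X(c)$ is exactly the complement in $\overline X(c)$ of the union of all rational curves.*

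*Proof.* The boundary components are unirational of positive dimension by Proposition 3.1. By specialization, each of their points lies on a rational curve. ∎

## 4 Integral Picard group

Throughout this section, $G^F$ is not of type ${}^2A_{2n}$ and $w$ has full $F$-support. For a position $j$ and a rational chamber $\mathbf b$, let $\Gamma_j(\mathbf b)$ be the component of $\bigcap_{l\ne j}D_l$ through $\mathbf b$. It is a projective line by Lemma 2.3. Its rational chambers form a panel of the building of $G^F$. In particular, any two rational chambers are joined by a chain of such lines.

### 4.1 The compactification

The following use of the Hodge index theorem is in the spirit of Nori's weak Lefschetz theorem [Nor].

**Lemma 4.1.** *Let $Y$ be a smooth connected projective variety of dimension $r\ge2$. Let $D$ be a reduced divisor that supports an ample divisor $H$, not necessarily effective. If a connected finite étale cover $\pi\colon Z\to Y$ splits completely over $D$, then it has degree one.*

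*Proof.* Write $\pi^*H=H^{(1)}+\dots+H^{(d)}$ according to the disjoint copies of $D$. Consider the form $(x,y)=x\cdot y\cdot(\pi^*H)^{r-2}$. The $H^{(i)}$ are pairwise orthogonal, and $(H^{(i)},H^{(i)})=(H^{(i)},\pi^*H)=H^r>0$. By the Hodge index theorem, $d=1$. ∎

*Proof of Theorem B.* We prove by induction on $r$ that, for every word of length $r$, the components of the compactification are simply connected.

*Step 1: admissible support.* By Proposition 3.1, a component $Y$ receives a dominant, purely inseparable rational map from $\mathbb P^r$. This map is defined outside codimension two. A connected étale cover of $Y$ pulls back to a connected étale cover of the domain of definition, which is simply connected by purity. So $Y$ is simply connected. It remains to treat words of full $F$-support in types ${}^3D_4$, ${}^2E_6$, $E_8$, $F_4$ and $G_2$.

*Step 2: surfaces.* If $r=2$, the type is $G_2$ or ${}^3D_4$ and $w$ is $F$-Coxeter. The boundary consists of projective lines meeting transversally. Its dual graph is the building of $G^F$, a generalized hexagon, which has diameter $6$ and girth $12$.

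Every point of a Coxeter variety is opposite to every rational chamber [Lus, Corollary 2.5]. Applied to $w$ and its cyclic shift, this gives $X(w)\subset A(w)$. Thus $D=\overline X(w)\setminus A(w)$ is a union of boundary lines, and it supports an ample divisor.

These lines correspond to the vertices of the hexagon that are opposite to neither end of the edge given by the Borel subgroup $TV$. They are the vertices at distance at most $4$ from that edge. Since the girth is $12$, they span a tree. A tree of projective lines is simply connected, so Lemma 4.1 applies.

*Step 3: $r\ge3$.* Let $Z\to\overline X(w)$ be a connected finite étale cover. Transport along the lines $\Gamma_j(\mathbf b)$ identifies the fibres of $Z$ over adjacent rational chambers.

Any two positions of $w$ define a subword of length two, whose components are simply connected by induction. So the identification does not depend on the choice of the position $j$ within an $F$-orbit. For the same reason, transport is trivial along closed galleries inside a residue of rank at most two. Buildings are simply $2$-connected [Ron, Theorem 4.3], so transport is trivial along all closed galleries. The fibres over the rational chambers are thereby identified with a single set $\Sigma$.

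By induction, $Z$ splits over each irreducible component of the boundary. The rational chambers of such a component are joined by lines $\Gamma_j(\mathbf b)$ inside it, so its sheets are labelled by $\Sigma$. Every connected component of the intersection of two boundary components contains a rational chamber, so the labellings agree on intersections. Hence $Z$ splits over the whole boundary. By Lemmas 2.2 and 4.1, the cover is trivial.

*Step 4: the Picard group.* By Kummer theory, $\operatorname{Pic}\overline X(w)$ has no torsion prime to $p$. The Picard variety is therefore zero, and the Picard group is finitely generated.

Let $E=k(\overline X(w))$. The $p$-torsion of the Picard group is the group of classes in $E^\times/E^{\times p}$ whose divisor is divisible by $p$. If it is nonzero, then the $p$-group $V^F$ fixes a nonzero class. The $p$-th power map on $E^\times$ is injective, and $H^1(V^F,E^\times)=0$ by Hilbert's Theorem 90. So this class is represented by some $f\in E^{V^F}=k(t_1,\dots,t_r)$.

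As $A(w)\to\mathbb A^r$ is étale and surjective, the divisor of $f$ on $\mathbb A^r$ is divisible by $p$. Then $f$ is a $p$-th power, which is a contradiction. ∎

### 4.2 The open variety

**Lemma 4.2.** *The map $\Pi\to\operatorname{Pic}\overline X(w)$ is a split injection.*

*Proof.* For each $F$-orbit, take the subword formed by its letters and choose a component of the corresponding subvariety. By Lemma 2.3, restriction to these components is a map $\operatorname{Pic}\overline X(w)\to\mathbb Z^r$. On each component, the vertices with types in other orbits are constant. So the generators $H_1,\dots,H_r$ of $\Pi$ map to the standard basis. ∎

**Lemma 4.3.** *Suppose $w$ is not $F$-Coxeter, and let $R$ be $0$ or $\mathbb Z[1/p]$. Let $E$ be a $\mathbb Q$-divisor supported on the boundary whose degree on every curve lies in $R$. Then, for each $j$, the coefficients of $mE$ along the components of $D_j$ are congruent modulo $R$.*

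*Proof.* For a rational chamber $\mathbf b$, let $f_j(\mathbf b)$ be the coefficient in $E$ of the component of $D_j$ through $\mathbf b$. The line $\Gamma_j(\mathbf b)$ meets $D_j$ transversally in its rational chambers. For $l\ne j$, it lies in one component of $D_l$ and misses the others. Hence
$$E\cdot\Gamma_j(\mathbf b)=\sum_{\substack{\mathbf a\in\Gamma_j(\mathbf b)\\ \mathbf a\text{ rational}}}f_j(\mathbf a)+\sum_{l\ne j}f_l(\mathbf b)\,(D_l\cdot\Gamma_j),\tag{4.1}$$
where $D_l\cdot\Gamma_j$ does not depend on $\mathbf b$.

Suppose the letters at positions $j$ and $l$ lie in distinct adjacent orbits $O$ and $O'$. On $\Gamma_j$, the bundles $\mathcal L_l(\omega_i)$ with $i\notin O$ have degree zero, and the degrees of those with $i\in O$ are consecutive powers of $q$. The node $i_l$ is adjacent either to one node of $O$ or to all of them. By (2.3), we obtain $D_l\cdot\Gamma_j=-m_{jl}\,q^a$ for some $a\geq 0$, with $m_{jl}\in\{1,m\}$. The $F$-orbits form a tree, and $m_{jl}\neq1$ occurs on at most one of its edges. This edge is the multiple bond in the untwisted case, and it joins a fixed node to a larger orbit in the twisted case.

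Assume that $f_j$ is constant modulo a $\mathbb Z[1/p]$-submodule $R'\subset\mathbb Q$ containing $R$. Let $\mathbf b'$ be a rational chamber on $\Gamma_l(\mathbf b)$. All the functions other than $f_l$ take the same value at $\mathbf b$ and $\mathbf b'$. Subtracting the two instances of (4.1) therefore gives
$$m_{jl}\,\big(f_l(\mathbf b)-f_l(\mathbf b')\big)\in R'.$$
Along the lines attached to the other positions, $f_l$ is constant. So $f_l$ is constant modulo $m_{jl}^{-1}R'$.

Some orbit occurs at least twice in $w$. For its positions $j$, the divisor $D_j$ is irreducible by Proposition 2.1, so $f_j$ is constant. Now propagate outwards from this orbit along the tree. Each path crosses the exceptional edge at most once, which proves the lemma. ∎

*Proof of Theorem C.* The group $\operatorname{Pic}X(w)$ is the quotient of $\operatorname{Pic}\overline X(w)$ by the classes of the boundary components. By Lemma 2.2, the map in the theorem is $\Pi/\langle D_1,\dots,D_r\rangle\to\operatorname{Pic}X(w)$, and every element of $\Pi$ is $\mathbb Q$-linearly equivalent to a rational combination of the $D_j$.

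For injectivity, let $L\in\Pi$ be linearly equivalent to an integral boundary divisor $E$. Then $E-\sum a_jD_j$ is numerically trivial for suitable $a_j\in\mathbb Q$. By Lemma 4.3 with $R=0$, the divisor $E$ has constant coefficients along each $D_j$. So $L\in\langle D_1,\dots,D_r\rangle$ by Lemma 4.2.

Next, take a torsion class on $X(w)$ and extend it to a line bundle $L$ on $\overline X(w)$. Then $L$ is $\mathbb Q$-linearly equivalent to a $\mathbb Q$-divisor $E$ on the boundary, and $E$ has integral degree on every curve. By Lemma 4.3 with $R=\mathbb Z[1/p]$, there is $N$ such that
$$mp^NE=E'+\sum_j a_jD_j,$$
with $E'$ an integral boundary divisor and $a_j\in\mathbb Q$. Thus a nonzero multiple of $mp^NL-E'$ lies in $\Pi$. By Theorem B and Lemma 4.2, the quotient $\operatorname{Pic}\overline X(w)/\Pi$ is torsion-free. Hence $mp^NL-E'\in\Pi$, and $mp^NL$ restricts to an element of $\widehat T_w$.

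Finally, suppose every orbit occurs at least twice. Then the $D_j$ are the irreducible components of the boundary. So $\operatorname{Pic}X(w)$ is the direct sum of $\widehat T_w$ and the free group $\operatorname{Pic}\overline X(w)/\Pi$. ∎

## 5 Appendix

### 5.1 Untwisted type $A$

Let $G^F=\mathrm{SL}_n(\mathbb F_q)$, and let $w\in S_n$ be a non-Coxeter element of full support with cycle lengths $n_1,\dots,n_a$. By Theorem C, the prime-to-$p$ torsion of $\operatorname{Pic}X(w)$ is dual to the kernel of the product of the norms
$$\mathbb F_{q^{n_1}}^\times\times\dots\times\mathbb F_{q^{n_a}}^\times\to\mathbb F_q^\times.$$
For $n=4$, the element $s_1w_0$ is a $4$-cycle, and we obtain a cyclic group of order $(q+1)(q^2+1)$. This agrees with the Schubert calculus of [Bar, Section 3.2].

### 5.2 An example with $p$-torsion

The power of $p$ in Theorem C cannot be dropped. Let $G^F=\mathrm{SL}_3(\mathbb F_2)$ and $w=s_1s_1s_2$, so that $|\widehat T_w|=3$. The variety $\overline X(w)$ is a $\mathbb P^1$-bundle over the blow-up of $\mathbb P^2$ in its seven rational points. The divisor $D_3$ is the preimage of the strict transforms of the seven rational lines.

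Take the four rational lines that miss a given rational point. Each of the other six points lies on exactly two of them. The sum $E$ of the corresponding components of $D_3$ is therefore equivalent to $2L$ for a line bundle $L$. If $L$ were equivalent to an integral boundary divisor $E'$, then $E'-E/2$ would be numerically trivial with non-constant coefficients along $D_3$. This contradicts Lemma 4.3, so $L$ has order $2$ in $\operatorname{Pic}X(w)$.
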